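# The Second Frequency Moment Is No Easier in Random Order Streams

Claude

*Autonomous unpublished manuscript*

## Abstract

The sketch of Alon, Matias and Szegedy approximates the second frequency moment $F_2$ within a factor $1\pm\epsilon$ using $O(\epsilon^{-2}\log n)$ bits. Braverman, Viola, Woodruff and Yang showed that when the stream arrives in random order, $\widetilde O(\epsilon^{-2}+\log n)$ bits suffice for every $F_p$ with $0<p<2$, and they left $p=2$ open. We show that no such saving is possible for $F_2$. There is a constant $c>0$ such that, for $n^{-c}\le\epsilon\le 1/40$, every one-pass algorithm needs $\Omega(\epsilon^{-2}\log n)$ bits on random order streams of length $n$, even if random bits and a clock are free. This matches the upper bound. The lower bound was previously known only for adversarial order, by a theorem of Braverman and Zamir.

## 1 Introduction

A streaming algorithm reads a sequence $\langle a_1,\dots,a_m\rangle$ of items from $[n]$ once and keeps a small memory. If item $i$ occurs $f_i$ times, the $p$-th frequency moment is $F_p=\sum_i f_i^p$. The case $p=2$ is the most widely used: it is the size of a self-join, and it measures how often two items of the stream coincide. Alon, Matias and Szegedy [AMS96] gave a $(1\pm\epsilon)$-approximation to $F_2$ with $O(\epsilon^{-2}\log n)$ bits when $m=\mathrm{poly}(n)$.

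For adversarial order, this problem is now well understood. Kane, Nelson and Woodruff [KNW10] proved the bound optimal when deletions are allowed. Braverman and Zamir [BZ25] proved an $\Omega(\epsilon^{-2}\log(\epsilon^2m))$ bound without deletions. Later work determined the complexity for very small $\epsilon$ [GZ26] and the dependence on the failure probability [SWZ26]. These lower bounds rely on carefully arranged streams.

In the *random order model*, which goes back to Munro and Paterson [MP80], the multiset of items is arbitrary but its order is uniformly random. Braverman, Viola, Woodruff and Yang [BVWY18] showed that $\widetilde O(\epsilon^{-2}+\log n)$ bits suffice in this model for all $0<p<2$. They obtained $O(\epsilon^{-2}+\log n)$ bits for $F_2$ under the promise $F_2\ge F_1\log n$, and posed the complexity for $p\ge2$ as an open problem. For $p>2$ and constant $\epsilon$, the polynomial bound $\Omega(n^{1-2/p})$ is now known to hold in random order [LZ23, BGL+24].

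For $p=2$, the known lower bounds were $\Omega(\epsilon^{-2})$ [CCM08] and, for deterministic algorithms, $\Omega(\log n)$ [BVWY18]. It remained open whether the true complexity is the sum of these quantities or their product.

### 1.1 Our Contribution

We show that it is the product.

- For $n^{-c}\le\epsilon\le1/40$, estimating $F_2$ in random order takes $\Theta(\epsilon^{-2}\log n)$ bits (Theorem 7). The savings of [BVWY18] therefore stop exactly at $p=2$. In this range of $\epsilon$, the theorem also implies the bound of [BZ25].
- The lower bound allows free random bits and a free clock, and its hard streams consist of i.i.d. samples. It applies equally to estimating a collision probability from $n$ samples, a problem studied in [CMVW16].
- Under the promise $F_2\ge R\cdot F_1$, we obtain an $\Omega((R\epsilon)^{-2}\log n)$ bound (Corollary 9). Thus the $O(\epsilon^{-2}+\log n)$ bound of [BVWY18] cannot be extended to any $R=o(\sqrt{\log n})$.

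The constant $c$ is small and we do not optimize it. We leave open the logarithmic factor for $n^{-1/2}<\epsilon<n^{-c}$, and the case of several passes.

### 1.2 Our Techniques

The reduction in [BZ25] ends its stream with many copies of a queried item. In random order these copies would also appear early and give the query away, so we need a different source of hardness.

We draw the stream from the uniform distribution perturbed by *needles*, which are hidden items of slightly larger probability. Detecting one needle is a well-studied problem [AMOP08, CMVW16, LZ23, BGL+24]. We use a Poisson number of needles at each of $L=\Theta(\log n)$ geometrically spaced rates, with every rate contributing equally to $F_2$. Estimating $F_2$ then amounts to estimating the intensity $\theta$ of the needles.

Needles of different rates repeat at different distances. As in [BGW20, BZ25], the information that a memory holds about different distances adds up. We turn this into the statement that $S$ bits can learn about only $O(S/L)$ needles in total. Close repetitions need care, because they help at many rates at once. We show that each rate they serve costs a constant number of additional bits.

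This statement alone gives only $S=\Omega(L/\epsilon)$. To obtain $L/\epsilon^2$, we must show that the other needles act as noise. Results of this kind are known when the instances belong to separate players [BGM+16] and when there are two players [SY26], but our needles are interleaved across the whole stream. We use an inequality (Lemma 4) that bounds the sensitivity to $\theta$ by two terms. The first is the total Hellinger influence of single needles. The second measures how far pairs of needles are from satisfying the cut-and-paste property of [BJKS04].

Two kinds of behavior violate cut-and-paste. An algorithm can notice a repetition and then forget which item caused it, and it can add the signals of many needles in one counter. We simulate the algorithm by a process that reveals the responsible needle in the first case, and also reveals any item about which too much is being learned. This is in the spirit of the clean-up steps in [GPW17, GSTW23]. The needles that remain hidden interact through a single Gram matrix, which the sampling noise of the stream keeps small.

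### 1.3 Roadmap

Section 2 gives definitions and three inequalities. Section 3 constructs the hard distribution. Section 4 derives the main theorem from a simulation theorem. Section 5 analyzes one short segment of the stream, and Section 6 combines the segments to prove the simulation theorem.

## 2 Preliminaries

**Definition 1 (Random Order Streaming)** *An $S$-bit algorithm keeps one of $2^S$ states between updates. Its transitions and its output may depend, at no cost, on the position in the stream and on an unlimited random string. It $\epsilon$-estimates $F_2$ if, for every multiset presented in uniformly random order, its output lies in $(1\pm\epsilon)F_2$ with probability at least $2/3$.*

We write $A\lesssim B$ if $A=O(B)$ with an absolute constant, and $A\asymp B$ if also $B\lesssim A$. For measures on a finite set, let
$$\mathrm{BC}(Q,Q')=\sum\sqrt{QQ'},\qquad H^2(Q,Q')=\tfrac12\sum\big(\sqrt Q-\sqrt{Q'}\big)^2.$$
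For probability measures, $H^2=1-\mathrm{BC}$, and the total variation distance is at most $\sqrt2H$.

Let $\varphi(u)=u^2/(1+|u|)$. This function is convex and 1-Lipschitz. It lies between $\frac12\min(u^2,|u|)$ and $\min(u^2,|u|)$, and $\varphi(u_1+\dots+u_r)\le r\sum_i\varphi(u_i)$. Also $\varphi(a-1)\asymp(\sqrt a-1)^2$ for $a\ge0$. Hence a random variable $a\ge0$ with $\mathbb Ea\le1$ satisfies
$$\mathbb E(1-\sqrt a)=\tfrac12\mathbb E(1-\sqrt a)^2+\tfrac12(1-\mathbb Ea)\asymp\mathbb E\varphi(a-1)+(1-\mathbb Ea).\tag{1}$$

For $a\ge0$ and real $b$, let $D(a,b)=(a-b)^2/(a+|a-b|)$, with $D(0,0)=0$. This is $a\,\varphi((b-a)/a)$, so $D$ is jointly convex and homogeneous, and therefore subadditive. It is at most $\min(|a-b|,(a-b)^2/a)$ and at least half of this. For $a,a'\ge0$,
$$(\sqrt a-\sqrt{a'})^2\le8D(a,b)+8D(a',b).\tag{2}$$
Indeed, if $|a-b|\ge|a'-b|$, the left side is at most $\min(2|a-b|,\,4(a-b)^2/a)$.

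The first lemma is a sequential form of an inequality of Jayram [Jay09].

**Lemma 2** *Let $a_1,\dots,a_r\ge0$ be adapted to a filtration, each with conditional mean at most $1$. Then $1-\mathbb E\prod_s\sqrt{a_s}\le10\sum_s\mathbb E(1-\sqrt{a_s})$.*

**Lemma 3** *Let $u_1,\dots,u_r\ge-1$ satisfy $\sum_{i\ge2}|u_i|\le\beta\le1/10$, and let $R=\prod_i(1+u_i)$. Then*
$$D\Big(R,\,1+\sum_iu_i\Big)\lesssim\beta r\sum_i\varphi(u_i).$$
*If also $|u_1|\le1$, then $\big|R-1-\sum_iu_i-\sum_{i<j}u_iu_j\big|\lesssim\beta r\sum_iu_i^2$.*

Let $\nu$ be a measure on a finite set $\mathcal X$. A multiset $\lambda\sim\mathrm{Poi}(\theta\nu)$ contains each $x$ independently a $\mathrm{Poisson}(\theta\nu(x))$ number of times. All integrals below are with respect to $\nu$. We use the Mecke identity [LP17],
$$\mathbb E\sum_{x\in\lambda}g(x,\lambda-x)=\theta\int\mathbb E\,g(x,\lambda),$$
and its iterate for pairs. The next lemma comes from the standard second moment calculation on Poisson space, applied to square roots of likelihoods.

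**Lemma 4** *For each multiset $\lambda$, let $Q_\lambda$ be a distribution on a fixed finite set, and let $E$ be a subset of that set. Put $f(\theta)=\mathbb E\,Q_\lambda(E)$ for $\lambda\sim\mathrm{Poi}(\theta\nu)$. Then*
$$(\theta f'(\theta))^2\le2\theta\int\mathbb EH^2(Q_\lambda,Q_{\lambda+x})+2\theta^2\iint\mathbb E\big[\mathrm{BC}(Q_{\lambda+x},Q_{\lambda+y})-\mathrm{BC}(Q_\lambda,Q_{\lambda+x+y})\big].$$

These three lemmas are proved in Section A.

## 3 The Hard Distribution

Let $\Delta=n^{c_0}$ for a small absolute constant $c_0>0$, and let $n$ be large. Set
$$L=\lfloor\log_2\Delta\rfloor,\quad B=\lceil\Delta^2\sqrt n\rceil,\quad T=\lceil n/B\rceil,\quad N^*=\lceil\Delta^5\rceil,\quad\delta=n^{-1/20}.$$
For each *level* $t\in[L]$, set
$$\alpha_t=\frac{2^t}{\Delta^2\sqrt n},\qquad N_t=\frac1{Ln\alpha_t^2}.$$

We write $O^*(f)$ for $\Delta^{O(1)}f$. A quantity is *negligible* if it is $O^*(n^{-\gamma})$ for an absolute constant $\gamma>0$. None of these exponents depends on $c_0$. We can therefore fix $c_0$ so that each of the finitely many negligible quantities below is $o(1)$. Note that $1/B\le\alpha_t=O^*(1/B)$, that $N^*\le T\le\sqrt n\le B$, and that $B/n\lesssim1/T=O^*(1/B)$.

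**Definition 5 (Multi-Level Needle Distribution)** *A* type *is a pair $x=(v,t)\in\mathcal X=[n]\times[L]$. It has label $v$, rate $\alpha_x=\alpha_t$ and measure $\nu(x)=N_t/n$. Let $U$ be uniform on $[n]$. For a multiset $\Lambda$ of at most $N^*$ types, let*
$$U_\Lambda=U+\sum_{x=(v,t)\in\Lambda}\alpha_t(\mathbf 1_v-U).$$
*For $\theta\in[1,2]$, draw the* needles *$\lambda\sim\mathrm{Poi}(\theta\nu)$. The stream consists of $n$ independent samples from $\pi_\lambda=\frac12(U+U_\lambda)$. If $|\lambda|>N^*$, we use $\pi_\lambda=U$.*

Given its multiset, this stream is in uniformly random order. We have $\int\alpha_x^2=1/n$ and $N:=\nu(\mathcal X)\le\Delta^4$. The probability that $|\lambda|>N^*-2$ is exponentially small in $\Delta$. The probability that two needles share a label is $O^*(1/n)$.

**Lemma 6** *With probability $1-o(1)$,*
$$n\|\pi_\lambda\|_2^2=1+\theta/4\pm\Delta^{-3/4}\quad\text{and}\quad F_2/n=2+\theta/4\pm2\Delta^{-3/4}.$$

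**Proof** When there are at most $N^*$ needles and their labels are distinct,
$$n\|\pi_\lambda\|_2^2=1+\frac n4\sum_{x\in\lambda}\alpha_x^2+O^*(1/n).$$
The variable $n\sum_{x\in\lambda}\alpha_x^2$ has mean $\theta$ and variance at most $2n\alpha_L^2\le2\Delta^{-2}$. Given a typical $\lambda$, the mean of $F_2$ is $n+n(n-1)\|\pi_\lambda\|_2^2$, and its variance is $O(n^2\|\pi_\lambda\|_2^2+n^3\|\pi_\lambda\|_3^3)=O(n^{3/2})$. Apply Chebyshev's inequality twice. ∎

## 4 A Generic Framework for the Lower Bound

The framework replaces the algorithm by a family of distributions for which both terms of Lemma 4 are small.

**Theorem 7 (Main Theorem)** *There is a constant $c>0$ such that, for all large $n$ and all $n^{-c}\le\epsilon\le1/40$, every one-pass algorithm that $\epsilon$-estimates $F_2$ on random order streams of length $n$ over $[n]$ uses $\Omega(\epsilon^{-2}\log n)$ bits.*

**Proof** Take $c=c_0/2$, so that $\epsilon\ge\Delta^{-1/2}$. We may assume that the space $S$ satisfies $1\le S\le\Delta^2$, since $\Delta^2\ge L/\epsilon^2$.

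Let the algorithm accept when its output exceeds $(2.25+5\epsilon)n$. By Lemma 6, it accepts with probability at most $1/3+o(1)$ when $\theta=1$, and at least $2/3-o(1)$ when $\theta=1+40\epsilon$. Fix its random string so that the gap remains at least $1/3-o(1)$.

Apply Theorem 8 below, and let $f(\theta)=\mathbb E\,Q_\lambda(E)$. Part (i) gives $f(1+40\epsilon)-f(1)\ge1/3-o(1)$. Parts (ii) and (iii) and Lemma 4 give $f'(\theta)^2\lesssim S/L+o(1)$ throughout $[1,2]$. Hence $\epsilon^2(S/L+o(1))\gtrsim1$, and $S\gtrsim L/\epsilon^2$. ∎

The same proof applies to estimating $\|\pi_\lambda\|_2^2$ from $n$ samples, using the first part of Lemma 6. We prove the following theorem in Section 6.

**Theorem 8 (Simulation)** *Consider a deterministic $S$-bit algorithm that accepts or rejects, where $1\le S\le\Delta^2$. There are distributions $Q_\lambda$ on a finite set, and a subset $E$, such that the following hold uniformly for $\theta\in[1,2]$.*

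*(i) The acceptance probability on the stream of Definition 5 is $\mathbb E\,Q_\lambda(E)\pm o(1)$.*

*(ii) $\int\mathbb EH^2(Q_\lambda,Q_{\lambda+x})\lesssim S/L+o(1)$.*

*(iii) $\iint\mathbb E\big[\mathrm{BC}(Q_{\lambda+x},Q_{\lambda+y})-\mathrm{BC}(Q_\lambda,Q_{\lambda+x+y})\big]\lesssim S/L+o(1)$.*

**Corollary 9** *Let $R\ge1$ and $n^{-c}\le\epsilon\le1/(160R)$. An algorithm that $\epsilon$-estimates $F_2$ on random order streams over $[n+1]$ of length at most $2n$, under the promise $F_2\ge RF_1$, uses $\Omega((R\epsilon)^{-2}\log n)$ bits.*

**Proof** Given a stream of length $n$ over $[n]$, insert $k=\lceil\sqrt{2Rn}\rceil$ copies of the item $n+1$ at uniformly random positions. This needs only the free randomness and clock. The resulting stream is in random order and satisfies the promise. Subtracting $k^2$ from the output estimates the original $F_2\ge n$ with error at most $\epsilon(F_2+3Rn)\le4R\epsilon F_2$. Apply Theorem 7. ∎

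## 5 Analysis of One Epoch

### 5.1 High Level Idea

We cut the stream into $T$ *epochs* of length at most $B$. Within one epoch, an algorithm is unlikely to notice any needle. We first split the effect of one needle into a bounded reweighting of the final state and a small remainder. We then show that several needles act almost independently. Everything in this section holds for an arbitrary program of the following kind.

**Definition 10 (Program)** *A program has $2^S$ states, where $1\le S\le\Delta^2$, and a fixed initial state $M_0$. At step $p\in[B]$, it computes $M_p$ from $M_{p-1}$, a symbol $\xi_p\in[n]$, and fresh coins. With probability $n^{-2}$, its last step moves to a uniformly random state. Let $K_\Lambda$ be the law of $M_B$ when the symbols are i.i.d. from $U_\Lambda$, and let $K=K_\emptyset$.*

It is convenient to add steps that do nothing for $p\le0$ and $p>B$. Unless stated otherwise, the symbols are uniform. We write $\mathbb E_v$ for the average over $v\in[n]$.

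For $p\le j$, define the random variables
$$\ell_{p,j}(v)=\frac{\mathbb P[M_j\mid M_{p-1},\xi_p=v]}{\mathbb P[M_j\mid M_{p-1}]}=n\,\mathbb P[\xi_p=v\mid M_{p-1},M_j],$$
$$h_{p,j}=1-\mathbb E_v\sqrt{\ell_{p,j}(v)},\qquad Z=\max_j\sum_{p\le j}h_{p,j}.$$
Since $\mathbb E_v\ell_{p,j}(v)=1$, equation (1) gives $h_{p,j}\asymp\mathbb E_v\varphi(\ell_{p,j}(v)-1)$.

Positions $p_1<\dots<p_k$ and an endpoint $p_{k+1}-1\ge p_k$ define *windows* $[p_i,p_{i+1}-1]$ and *checkpoints* $M_{p_1-1},\dots,M_{p_{k+1}-1}$. By the Markov property, setting $\xi_{p_i}=v_i$ for some of the $i$ multiplies the law of the checkpoints by the product of the corresponding factors $\ell_{p_i,p_{i+1}-1}(v_i)$. Each factor has mean one given the earlier checkpoints. We call this fact *factorization*.

**Lemma 11** *(a) For every $j$,*
$$\sum_p\mathbb Eh_{p,j}\le\sum_p\mathbb E\,\mathbb E_v[\ell_{p,j}(v)\ln\ell_{p,j}(v)]\le S.$$
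*This also holds for a run started from any state at any time.*

*(b) $\mathbb EZ^2=O^*(1)$, and $\mathbb E[Z\mid M_B=M]=O^*(1)$ for every state $M$.*

**Proof** (a) The first inequality compares Hellinger distance with relative entropy. The $p$-th term of the middle sum is $I(\xi_p;M_j\mid M_{p-1})$, in nats. It is unchanged if we condition instead on all symbols and coins before step $p$. The chain rule bounds the sum by the entropy of $M_j$.

(b) Fix $j$ and a possible value $M$ of $M_j$. Let $u_p=\mathbb P[M_j=M\mid M_p]/\mathbb P[M_j=M\mid M_{p-1}]$. Given the run before step $p$, the mean of $u_p^{-1/2}$ conditioned on $M_j=M$ equals the unconditioned mean of $u_p^{1/2}$. By Jensen's inequality over the coins, this is at most $1-h_{p,j}$, evaluated at $M_j=M$.

Thus, conditioned on $M_j=M$, the product $\prod_pu_p^{-1/2}e^{h_{p,j}}$ has mean at most one. Since $\prod_pu_p=1/\mathbb P[M_j=M]$,
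$$\mathbb E\big[e^{\sum_ph_{p,j}}\mid M_j=M\big]\le\mathbb P[M_j=M]^{-1/2}.$$
Averaging over $M$ and summing over $j$ gives $\mathbb Ee^Z\le B2^{S/2}$. Both claims follow, since $K(M)\ge n^{-2}2^{-S}$ for every $M$. ∎

### 5.2 Contributions from One Needle

**Theorem 12** *For each type $x$, there are a function $k_x$ from states to $[-1,1]$ and a nonnegative measure $q_x$ with*
$$K_x=(1+k_x)K+q_x.$$
*Write $|q_x|$ for the mass of $q_x$, and let $c_x=\mathbb E_Kk_x^2+|q_x|$ and $G(x,y)=\mathbb E_K[k_xk_y]$. Then:*

*(a) $\int c_x\lesssim S/(LT)$.*

*(b) $\int k_x(M)^2=O^*(1/B)$ for every state $M$.*

*(c) For every $w:\mathcal X\to[0,W]$,*
$$\iint w(x)w(y)G(x,y)\lesssim\frac1T\int(w-1)^2+O^*(W^2B^{-3/2}).$$

Part (a) is the source of the logarithmic factor, so its proof can afford to lose only constants.

**Proof** *Step 1: short blocks.* Fix a level with rate $\alpha$. In this step, expectations include a uniform label $v$. Let $b=\lfloor1/(400\alpha)\rfloor$ and $\omega_d=(\alpha d)^{-1/2}$ for $1\le d\le b$. Then $\omega_d\ge1$ and $\alpha\sum_d\omega_d\le1/10$.

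For $a\le j\le a+b$, *plant* $v$ by setting each symbol in $(a,j]$ to $v$ independently with probability $\alpha$. Let $\rho_{a,j}$ be the resulting likelihood ratio of $M_j$ given $M_a$. Switching on the planting one position at a time, from left to right, gives $\rho_{a,j}-1=\mathrm{lin}_{a,j}+\mathrm{rem}_{a,j}$, where
$$\mathrm{lin}_{a,j}=\alpha\sum_{a<p\le j}\mathbb E[\ell_{p,j}(v)-1\mid M_a,M_j,v],$$
$$\mathrm{rem}_{a,j}=\alpha\sum_{a<p\le j}\mathbb E[(\rho_{a,p-1}-1)(\ell_{p,j}(v)-1)\mid M_a,M_j,v].$$
For fixed $j$, write $u_d=\ell_{j-d+1,j}(v)-1$, and let
$$\tau_j=\alpha\sum_{d=1}^b\mathbb E\min\{u_d^2/\omega_d,\,|u_d|\}.$$

Split each $u_d$ according to whether $|u_d|\le\omega_d$. Bound the large parts in $L^1$, and bound the small parts in $L^2$ by Cauchy–Schwarz with weights $\omega_d$. This gives
$$\mathbb E\varphi(\mathrm{lin}_{a,j})\le\tau_j.$$

For the remainder, write $\rho=\rho_{a,j-d}$. When $|\rho-1|>1$, we use $\mathbb E[|u_d|\mid M_a,M_{j-d},v]\le2$. When $|\rho-1|\le1$, we use
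$$|\rho-1||u_d|\le\omega_d(\rho-1)^2+\min\{u_d^2/\omega_d,|u_d|\}.$$
Together these give
$$\mathbb E|\mathrm{rem}_{a,j}|\le\tau_j+4\alpha\sum_{d=1}^{j-a}\omega_d\,\mathbb E\varphi(\rho_{a,j-d}-1).$$

Let $\tau=\sum_{j=1}^{2B}\tau_j$ and $\Phi=\max_{0\le i\le b}\sum_a\mathbb E\varphi(\rho_{a,a+i}-1)$. Only intervals that meet $[1,B]$ contribute to $\Phi$. As $\varphi$ is 1-Lipschitz, the two bounds imply $\Phi\le2\tau+0.4\Phi$. Therefore
$$\sum_a\mathbb E\big[\varphi(\mathrm{lin}_{a,a+b})+|\mathrm{rem}_{a,a+b}|\big]\lesssim\tau.$$
Choose the residue class of $a$ modulo $b$ that contributes least. It covers the epoch by $O^*(1)$ *blocks* of length $b$, whose total contribution is $O(\alpha\tau)$.

Index the blocks by $s$, and write $\rho_s,\mathrm{lin}_s,\mathrm{rem}_s$ for their variables. For a fixed type $x$, put $e_x=\sum_s\mathbb E[\varphi(\mathrm{lin}_s)+|\mathrm{rem}_s|]$.

We now sum over levels. For fixed $d$, the numbers $\omega_d$ of the relevant levels are at least one and form a geometric progression. For every $u\ge-1$,
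$$\sum_{i\ge0}\min\{2^{-i/2}u^2,|u|\}\lesssim(1+u)\ln(1+u)-u.$$
Indeed, both sides have order $u^2$ for $|u|\le1$, and order $u(1+\ln u)$ for $u>1$. Since $N_t\alpha_t^2=1/(Ln)$, Lemma 11(a) yields
$$\int e_x\lesssim\frac1{Ln}\sum_{j=1}^{2B}\sum_p\mathbb E[\ell_{p,j}(v)\ln\ell_{p,j}(v)]\lesssim\frac S{LT}.\tag{3}$$

*Step 2: the decomposition.* Fix $x=(v,t)$, and define
$$\rho_s^\circ=\min\{\rho_s,(1+\mathrm{lin}_s)_+\},\qquad Y_x=\min\Big\{2,\prod_s\rho_s^\circ\Big\}-1,\qquad k_x(M)=\mathbb E[Y_x\mid M_B=M].$$
The product $\prod_s\rho_s$ is the likelihood ratio of the states at the block boundaries, and it is at least $1+Y_x$. Hence $q_x=K_x-(1+k_x)K$ is nonnegative, and $|q_x|=-\mathbb EY_x$.

Both $\rho_s-\rho_s^\circ$ and $|\rho_s^\circ-1-\mathrm{lin}_s|$ are at most $|\mathrm{rem}_s|$. By (1) and Lemma 2, the product $\rho^\circ=\prod_s\rho_s^\circ$ therefore satisfies
$$\mathbb E\varphi(\rho^\circ-1)+(1-\mathbb E\rho^\circ)\lesssim e_x.$$
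Both $Y_x^2$ and $(\rho^\circ-2)_+$ are at most $2\varphi(\rho^\circ-1)$. It follows that $c_x\lesssim e_x$, and (3) proves (a).

*Step 3: bounds for each final state.* Put $A_s=|\mathrm{lin}_s|+(1-\rho_s)_+$ and $A=\sum_sA_s$, so that $|\rho_s^\circ-1|\le A_s$.

Consider a block $(a,a+b]$. Each of the two terms of $A_s$ is at most the conditional expectation, given the block's boundary states, of a sum
$$\sum_{p\le j}\gamma_{p,j}|\ell_{p,j}(v)-1|$$
over intervals in the block. Here the weights are fixed and nonnegative, with $\sum\gamma_{p,j}\le1$ and $\sum_j\max_p\gamma_{p,j}\le2\alpha$. For $|\mathrm{lin}_s|$, take $\gamma_{p,a+b}=\alpha$. For $(1-\rho_s)_+$, apply factorization to the planted positions and use $\prod\ell\ge1-\sum|\ell-1|$. The weight $\gamma_{p,j}$ is then the probability that $[p,j]$ is a window. It is at most $\alpha^2$ for $j<a+b$, and at most $\alpha$ for $j=a+b$.

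Given its boundary states, the block is independent of $M_B$. Convexity of $\varphi$ and Lemma 11(b) now give, for every $M$,
$$\mathbb E_v\,\mathbb E[\varphi(A)\mid M_B=M]\le O^*(\alpha)\,\mathbb E[Z\mid M_B=M]=O^*(1/B).\tag{4}$$
Since $|Y_x|\lesssim\min(1,A)$, this proves (b).

*Step 4: comparison with the linear part.* Let
$$k_x^{\rm lin}(M)=\mathbb E\Big[\sum_s\mathrm{lin}_s\,\Big|\,M_B=M\Big]=\alpha_x\sum_{p=1}^B\mathbb E[n\mathbf 1\{\xi_p=v\}-1\mid M_B=M].$$
The difference $|Y_x-\sum_s\mathrm{lin}_s|$ is $O(A)$. It is also $O(\varphi(A)+\sum_s|\mathrm{rem}_s|)$, by expanding the product when $A\le1/2$.

Let $X(M)=\int|k_x(M)-k_x^{\rm lin}(M)|$. The first bound and (4) give $X(M)=O^*(B^{-1/2})$ for every $M$. The second, with (3) and (4), gives $\mathbb E_KX=O^*(1/B)$. Hence $\mathbb E_KX^2=O^*(B^{-3/2})$.

Finally, $\int w(x)k_x^{\rm lin}=\mathbb E[\sum_pg(\xi_p)\mid M_B]$, where
$$g(v)=\sum_tN_t\alpha_t\big(w(v,t)-\mathbb E_{v'}w(v',t)\big).$$
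The function $g$ has mean zero. By Cauchy–Schwarz over the levels,
$$\mathbb E_K\Big(\int w\,k^{\rm lin}\Big)^2\le B\,\mathbb E_vg(v)^2\le B\Big(\sum_tN_t\alpha_t^2\Big)\int(w-1)^2=\frac Bn\int(w-1)^2.$$
The left side of (c) equals $\mathbb E_K(\int wk)^2$, which is at most $2\mathbb E_K(\int wk^{\rm lin})^2+2W^2\mathbb E_KX^2$. This proves (c). ∎

### 5.3 Contributions from Several Needles

Let $K_\Lambda^{\rm add}=K+\sum_{y\in\Lambda}(K_y-K)$. This is a signed measure.

**Lemma 13** *There is a symmetric function $d^0\ge0$ on $\mathcal X^2$, with $\iint d^0=O^*(\delta/B)$, such that every set $\Lambda$ of at most $N^*$ types satisfies*
$$\sum_MD\big(K_\Lambda(M),K_\Lambda^{\rm add}(M)\big)\le\sum_{\{x,y\}\subseteq\Lambda}d^0(x,y).$$

**Proof** The claim is trivial for $|\Lambda|\le1$. Put each position of $[B]$ into a *pool* independently with probability $r=N^*\alpha_L=O^*(1/B)$. Assign each pool point independently to the needle $y\in\Lambda$ with probability $\alpha_y/r$, and otherwise to no needle. With $J=\lceil6rB\rceil=O^*(1)$, the pool has more than $J$ points with probability at most $2^{-J}\le n^{-2}$.

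For $\Lambda'\subseteq\Lambda$, let $\mathbb P_{\Lambda'}$ be the law under which points assigned to needles in $\Lambda'$ carry their labels and all other symbols are uniform. Under this law, the symbols are i.i.d. from $U_{\Lambda'}$.

The pool and the endpoint $B$ define windows. Write $\ell_i$ and $h_i$ for the variables of the $i$-th window. Let $R_y$ be the product of $\ell_i(v)$ over the points assigned to $y$, where $v$ is the label of $y$. By factorization, the pool, assignment and checkpoints have density $\prod_{y\in\Lambda'}R_y$ under $\mathbb P_{\Lambda'}$ with respect to $\mathbb P_\emptyset$. Put $R=\prod_{y\in\Lambda}R_y$ and $R^{\rm add}=1+\sum_{y\in\Lambda}(R_y-1)$. By convexity of $D$, it suffices to bound $\mathbb E_\emptyset D(R,R^{\rm add})$.

*Estimates on windows.* Under $\mathbb P_\emptyset$, the pool is independent of the run. Summing over the possible window boundaries gives
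$$\mathbb E_\emptyset\sum_ih_i\le r(rB+1)\mathbb EZ=O^*(B^{-1}),\qquad\mathbb E_\emptyset\sum_ih_ih_{i+1}\le r^2(rB+1)\mathbb EZ^2=O^*(B^{-2}).\tag{5}$$

We also need a conditional estimate. Suppose $\Lambda'\subseteq\{y\}$. Condition on the states before a position $p_0$, and on the pool and assignment up to $p_0$. Then
$$\mathbb E_{\Lambda'}\Big[\sum h_i\text{ over the points after }p_0\text{ not assigned to }y\Big]\le rS(2rB+1)=O^*(B^{-1}).\tag{6}$$
To see this, condition further on the positions assigned to $y$. The other positions then join the pool independently of the run, each with probability at most $r$. A counted window $[p,j]$ contains no position assigned to $y$. The symbols are uniform on the longest such stretch after $p_0$ ending at $j$, so Lemma 11(a) bounds the sum of $\mathbb Eh_{p,j}$ over the relevant $p$ by $S$. The interval $[p,j]$ is a window with probability at most $r^2$, or at most $r$ if $j=B$ or $j+1$ is assigned to $y$. Summing over $j$ proves (6).

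*At most one needle is noticed.* Call a point $i$ assigned to a needle with label $v$ *noticed* if $|\ell_i(v)-1|>\delta$. Let $\mathcal B$ be the event that the pool has more than $J$ points, or that points of two different needles are noticed. Outside $\mathcal B$, Lemma 3 applies with $\beta=2J\delta$, and gives
$$D(R,R^{\rm add})\le O^*(\delta)\sum_y\varphi(R_y-1).$$
The number $\hat c_y=\mathbb E_\emptyset\varphi(R_y-1)$ depends only on $y$. By (1), Lemma 2 and (5), we have $\int\hat c_y=O^*(1/B)$.

*Two needles are noticed.* Suppose that the first noticed point $i$ belongs to $y$. Suppose also that the first noticed point of a different needle is $i'\le J$, and that it belongs to $y'$, with label $v'$.

In computing the probability of this event under $\mathbb P_{\Lambda'}$, the factors after $i'$ integrate to one. The earlier factors of needles other than $y$ have product at most $(1+\delta)^J\le2$. Write $R_y^{<i'}$ for the product of the factors of $y$ before $i'$. For every $\Lambda'\subseteq\Lambda$, the probability, summed over $i$ and $i'$, is at most
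$$d^1(y,y')=2\sum_{i<i'\le J}\mathbb E_\emptyset\Big[\mathbf 1\{i\text{ is the first noticed point of }y\}\,(1+R_y^{<i'})\,(1+\ell_{i'}(v'))\,\mathbf 1\{i'\text{ is a noticed point of }y'\}\Big].$$
This depends only on $y$ and $y'$.

For any window, $\mathbb E_v[(1+\ell_i(v))\mathbf 1\{|\ell_i(v)-1|>\delta\}]\lesssim\delta^{-2}h_i$. Averaging over $v'$ therefore bounds $d^1$ by $O(\delta^{-2})$ times
$$\sum_{\Lambda'\subseteq\{y\}}\mathbb E_{\Lambda'}\Big[\mathbf 1\{y\text{ has a first noticed point }i\le J\}\sum_{i'>i\text{ not assigned to }y}h_{i'}\Big].$$
Now average over the label $v$ of $y$. The density of $\mathbb P_{\Lambda'}$ through window $i$ is at most $2(1+\ell_i(v))$ on the indicated event. Hence the terms with $i'=i+1$ contribute $O(\delta^{-2})\,\mathbb E_\emptyset\sum_ih_ih_{i+1}$. For the terms with $i'>i+1$, apply (6) with $p_0$ the position of point $i+1$. They contribute $O(\delta^{-2})\,\mathbb E_\emptyset\sum_ih_i\cdot O^*(B^{-1})$. By (5),
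$$\iint d^1=O^*(\delta^{-4}B^{-2})\le O^*(\delta/B).$$

On $\mathcal B$, we use $D(R,R^{\rm add})\le R+N^*+\sum_yR_y$. The contribution of this event is at most
$$(2N^*+1)\max_{\Lambda'}\mathbb P_{\Lambda'}(\mathcal B)\le(2N^*+1)\Big(n^{-2}+\sum_{y\ne y'}d^1(y,y')\Big).$$
We may thus take $d^0(x,y)=O^*(1)\big(\delta\hat c_x+\delta\hat c_y+d^1(x,y)+d^1(y,x)+n^{-2}\big)$. ∎

### 5.4 The Ideal Transition

We now replace $K_\Lambda$ by a transition in product form. A state $M$ *hits* $x$ if $|k_x(M)|>\delta$. By Theorem 12(b),
$$\nu\{x:M\text{ hits }x\}=O^*(\delta^{-2}/B)\quad\text{for every }M.\tag{7}$$
Define
$$d(x,y)=d^0(x,y)+K\{M:M\text{ hits both }x\text{ and }y\}.$$
Then $\iint d=O^*(\delta/B)$, and
$$|G(x,y)|\le\min\{\delta+d(x,y),\ (c_x+c_y)/2\}.\tag{8}$$

Call a set $\Lambda$ *regular* if $|\Lambda|\le N^*$, each member has $c_y\le1$, and each pair has $d(x,y)\le\sqrt\delta$. For such a set, let
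$$\mathrm{err}(\Lambda)=\sqrt\delta\sum_{y\in\Lambda}c_y+\sum_{\{x,y\}\subseteq\Lambda}d(x,y),\qquad g_\Lambda=\sum_{\{x,y\}\subseteq\Lambda}G(x,y),$$
$$P_\Lambda(M)=\mathbf 1\{M\text{ hits at most one member of }\Lambda\}\prod_{y\in\Lambda}(1+k_y(M)).$$
The quantity $\mathrm{err}(\Lambda)$ is negligible.

An *outcome* is a pair $(M,\bot)$, or a pair $(M,y)$ that names a needle $y\in\Lambda$. Give the outcomes the weights
$$\widetilde K_\Lambda(M,\bot)=K(M)P_\Lambda(M)e^{-g_\Lambda},\qquad\widetilde K_\Lambda(M,y)=q_y(M).\tag{9}$$
Let $z_\Lambda$ be the total weight. The *ideal transition* is $\widehat K_\Lambda=\widetilde K_\Lambda/z_\Lambda$.

**Lemma 14** *Let $\Lambda$ be regular.*

*(a) $z_\Lambda=1+O^*(\mathrm{err}(\Lambda))$.*

*(b) The squared Hellinger distance between $K_\Lambda$ and the state marginal of $\widehat K_\Lambda$ is $O^*(\mathrm{err}(\Lambda))$.*

*(c) If $\Lambda=\Lambda'+x$ and $\rho=\widehat K_\Lambda/\widehat K_{\Lambda'}$, then under $\widehat K_{\Lambda'}$,*
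$$\mathbb E(\rho-1)^2+(1-\mathbb E\rho)\lesssim c_x+O^*(\mathrm{err}(\Lambda)).$$

**Proof** Abbreviate $g=g_\Lambda$, $\mathrm{err}=\mathrm{err}(\Lambda)$ and $q=\sum_y|q_y|$. By (8), the sum of $|G(x,y)|$ over the pairs in $\Lambda$ is both $O^*(\sqrt\delta)$ and $O^*(\sum_yc_y)$. Its square is therefore $O^*(\mathrm{err})$, and so is $|g|q$.

On states that hit at most one member, apply Lemma 3 with $\beta=N^*\delta$. The other states have $K$-probability at most $\mathrm{err}$. On them, $P_\Lambda=0$ and both polynomial approximations in Lemma 3 are $O^*(1)$. Since $\mathbb E_Kk_y=-|q_y|$, we obtain
$$\mathbb E_KP_\Lambda=1-q+g+O^*(\mathrm{err}),\qquad\mathbb E_KD\Big(P_\Lambda,1+\sum_yk_y\Big)=O^*(\mathrm{err}).$$
The first equation gives $z_\Lambda=e^{-g}\mathbb E_KP_\Lambda+q=1+O^*(\mathrm{err})$, which is (a).

Let $K'=KP_\Lambda+\sum_yq_y$. Since $K_\Lambda^{\rm add}=K(1+\sum_yk_y)+\sum_yq_y$, the second equation and subadditivity give $\sum_MD(K',K_\Lambda^{\rm add})=O^*(\mathrm{err})$. Lemma 13 and (2) imply $H^2(K_\Lambda,K')=O^*(\mathrm{err})$. The state marginal of $\widehat K_\Lambda$ differs from $K'$ pointwise by a factor $1+O(|g|+|z_\Lambda-1|)$. This proves (b).

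For (c), we have $1-\mathbb E\rho=|q_x|/z_\Lambda\lesssim c_x$. On an outcome naming a member of $\Lambda'$, the ratio is $z_{\Lambda'}/z_\Lambda$. On a possible outcome $(M,\bot)$, it is zero if $M$ hits both $x$ and a member of $\Lambda'$. Otherwise it equals
$$\frac{z_{\Lambda'}}{z_\Lambda}(1+k_x(M))\exp\Big(-\sum_{y\in\Lambda'}G(x,y)\Big).$$
Finally, $\widehat K_{\Lambda'}(M,\bot)\lesssim K(M)$, because $P_{\Lambda'}\le2(1+\delta)^{N^*}\le3$. The bound on $\mathbb E(\rho-1)^2$ follows. ∎

## 6 The Simulation

Fix the deterministic algorithm of Theorem 8. At the end of each epoch, replace its state by a uniformly random state with probability $n^{-2}$. This changes the acceptance probability negligibly.

For an epoch, a starting state $M$ and a set $V$ of known needles, define the following program. At each step it feeds the algorithm its own symbol with probability $1/2$, and an independent sample from $U_V$ otherwise. A short last epoch is padded with idle steps. For $V\subseteq\lambda$, we have $\pi_\lambda=\frac12(U_V+U_{\lambda\setminus V})$. Hence this program's $K_{\lambda\setminus V}$ is exactly the algorithm's transition over the epoch.

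---

**Algorithm 1: Simulation on the needles $\lambda$**

**Initialize:** Abort if $|\lambda|>N^*$ or if $\lambda$ repeats a type. Let $M$ be the initial state. Let the set of *alive* types be $\mathcal A=\mathcal X$, and set $\mathrm{cost}(x)=0$ for every $x$. The current program is always the one for the current epoch, the state $M$, and $V=\lambda\setminus\mathcal A$.

**For each epoch:**

1. While some $x\in\mathcal A$ has $\mathrm{cost}(x)+c_x>1$, *query* the first such $x$: record whether $x\in\lambda$ and remove $x$ from $\mathcal A$. If $x\in\lambda$, the program changes, and all $c_y$ are recomputed.
2. Add $c_x$ to $\mathrm{cost}(x)$ for all $x\in\mathcal A$. A pair of alive types is *spoiled* if its values $d(x,y)$, summed over the epochs up to and including this one, exceed $\sqrt\delta$. Abort if $\Lambda=\lambda\cap\mathcal A$ contains a spoiled pair.
3. Draw and record an outcome from $\widehat K_\Lambda$, and update $M$. If the outcome names a needle, remove it from $\mathcal A$.

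---

The *transcript* $\Pi$ consists of the recorded answers and outcomes. It determines $\mathcal A$, $V$, the programs and the costs at all times. If the simulation aborts, we replace the transcript by the symbol $\dagger$. Let $Q_\lambda$ be the resulting law, and let $E$ be the set of transcripts other than $\dagger$ whose last state accepts. We write $\mathbb P_\lambda$ for probabilities of events during the simulation on $\lambda$.

Every set $\Lambda$ used in line 3 is regular. Each needle accumulates cost at most one, and each pair accumulates at most $\sqrt\delta$. Hence, along every run,
$$\sum_{\text{epochs}}\mathrm{err}(\Lambda)=O^*(\sqrt\delta).\tag{10}$$

A run uses at most $T+N^*\le2T$ programs. Each queried type has $\mathrm{cost}(x)+c_x>1$ for one of them. Theorem 12(a) and the bound on $\iint d$ therefore give, along every run,
$$\int\mathrm{cost}(x)+\nu\{\text{queried types}\}\lesssim S/L,\qquad(\nu\times\nu)\{\text{pairs ever spoiled}\}=O^*(\sqrt\delta).\tag{11}$$

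### 6.1 Adding a Needle

Run the simulation on $\lambda$ and fix a type $x$. Let $\rho_e$ be the ratio of Lemma 14(c) for the outcome of epoch $e$, provided that $x$ is alive after line 1 and that the simulation on $\lambda+x$ would not yet have aborted. In the first epoch where this fails, put $\rho_e=0$, and afterwards put $\rho_e=1$.

A partial transcript with $x$ alive that is possible for $\lambda+x$ is also possible for $\lambda$. The ratio of its two probabilities is the product of the $\rho_e$ over its completed epochs.

**Lemma 15** *The product of the $\rho_e$, stopped at any stopping time, has second moment $O(1)$ under $\mathbb P_\lambda$.*

**Proof** By Lemma 14(c), the conditional second moment of $\rho_e$ is at most $1+\gamma_e$. Here $\gamma_e\lesssim c_x+O^*(\mathrm{err}(\Lambda+x))$ while the ratio is in use, and $\gamma_e=0$ otherwise. The numbers $\gamma_e$ are determined before the outcome is drawn. Their sum is $O(1)$, by the bound $\mathrm{cost}(x)\le1$ and by (10) for $\lambda+x$. The claim follows because $\prod_e\rho_e^2e^{-\gamma_e}$ is a supermartingale. ∎

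**Lemma 16** *For $\lambda\sim\mathrm{Poi}(\theta\nu)$, the following are negligible:*
$$\mathbb EQ_\lambda(\dagger),\qquad\int\mathbb EQ_{\lambda+x}(\dagger),\qquad\int\mathbb E\,\mathbb P_\lambda[x\text{ forms a spoiled pair with a member of }\lambda].$$

**Proof** Let $E_{xy}$ be the event that the simulation reaches line 2 with $\{x,y\}$ spoiled. By (11), $\iint\mathbb P_\lambda(E_{xy})=O^*(\sqrt\delta)$ for every $\lambda$. Stop at the first time this event occurs. Lemma 15 and Cauchy–Schwarz give
$$\mathbb P_{\lambda+x}(E_{xy})\lesssim\mathbb P_\lambda(E_{xy})^{1/2},\qquad\mathbb P_{\lambda+x+y}(E_{xy})\lesssim\mathbb P_\lambda(E_{xy})^{1/4}.$$
By Jensen's inequality and $N=O^*(1)$, both left sides have negligible double integrals.

A union bound over the needles and the Mecke identity bound the third quantity by $\theta\iint\mathbb E\,\mathbb P_{\lambda+y}(E_{xy})$. In the same way, the probability of aborting in line 2 is at most $\theta^2\iint\mathbb E\,\mathbb P_{\lambda+x+y}(E_{xy})$. An initial abort has negligible probability, so the first quantity is negligible.

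The second quantity equals $\theta^{-1}\mathbb E[|\lambda|Q_\lambda(\dagger)]$. It is at most $N^*\mathbb EQ_\lambda(\dagger)$ plus a negligible Poisson tail. ∎

### 6.2 Proof of Theorem 8

**Part (i).** Consider a variant of Algorithm 1. In line 3, it draws the new state from $K_\Lambda$, and draws the other coordinate of the outcome from its conditional law under $\widehat K_\Lambda$, using $\bot$ if that law is undefined. Until it aborts, this variant follows the true states of the algorithm.

Apply Lemma 2 under $\mathbb P_\lambda$ to the likelihood ratios of the variant, taking them to be one after an abort. By Lemma 14(b) and (10), the two runs are at negligible Hellinger distance. Thus the acceptance probability given $\lambda$ differs from $Q_\lambda(E)$ by at most $Q_\lambda(\dagger)$ plus a negligible amount. Lemma 16 finishes the proof.

**Part (ii).** The pairs $(\lambda,x)$ for which $\lambda+x$ aborts initially contribute negligibly. For the others, we have $\mathrm{BC}(Q_\lambda,Q_{\lambda+x})\ge\mathbb E\prod_e\sqrt{\rho_e}$, with the expectation under $\mathbb P_\lambda$. Lemma 2, equation (1), Lemma 14(c) and (10) give
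$$\begin{aligned}H^2(Q_\lambda,Q_{\lambda+x})\lesssim{}&\mathbb E\,\mathrm{cost}(x)+\mathbb P_\lambda[x\text{ is queried}]+Q_\lambda(\dagger)\\&+\mathbb P_\lambda[x\text{ forms a spoiled pair with a member of }\lambda]+O^*(\sqrt\delta).\end{aligned}$$
Integrate over $x$, average over $\lambda$, and apply (11) and Lemma 16.

**Part (iii).** We may assume that $\lambda$ has no repeated type and that $|\lambda|\le N^*-2$, since other $\lambda$ contribute negligibly. The symbol $\dagger$ contributes at most $N\int\mathbb EQ_{\lambda+x}(\dagger)$, which is negligible by Lemma 16. The diagonal $x=y$ has measure $O^*(1/n)$.

For a transcript $\Pi\ne\dagger$ with $Q_\lambda(\Pi)>0$, define
$$w(x)=\sqrt{Q_{\lambda+x}(\Pi)/Q_\lambda(\Pi)},\qquad G_\Pi(x,y)=\sum_eG_e(x,y).$$
The sum is over the epochs whose outcome has the form $(M,\bot)$, and $G_e$ is the function $G$ of that epoch's program. The function $w$ vanishes on types that are not alive at the end. For types that are alive, (8) gives $|G_\Pi(x,y)|\le1$.

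Call a pair *bad* for $\Pi$ if it is ever spoiled, or if the state of one of these outcomes hits both members. By (7) and (11), the bad pairs have measure at most
$$O^*(\sqrt\delta)+T\cdot O^*(\delta^{-4}B^{-2}),$$
which is negligible for every $\Pi$.

Suppose that $x\ne y$, that $\Pi\ne\dagger$, and that $Q_{\lambda+x}(\Pi)Q_{\lambda+y}(\Pi)>0$. Then both types are alive at the end, since revealing either one would distinguish $\lambda+x$ from $\lambda+y$. In particular, $Q_\lambda(\Pi)>0$.

If the pair is not bad, the simulation on $\lambda+x+y$ does not abort along $\Pi$. Moreover, each outcome $(M,\bot)$ hits at most one of its alive needles. Formula (9), multiplied over the epochs, then gives
$$Q_\lambda(\Pi)\,Q_{\lambda+x+y}(\Pi)=Q_{\lambda+x}(\Pi)\,Q_{\lambda+y}(\Pi)\,\exp\big(-G_\Pi(x,y)\pm\eta\big).$$
The error $\eta$ comes from the normalizing constants. It is negligible by Lemma 14(a) and (10).

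Now use $1-e^{-u}\le u$ for pairs that are not bad, and the bound $|G_\Pi|\le1$ for bad pairs. Up to negligible terms, the left side of (iii) is at most
$$\mathbb E\iint w(x)w(y)\Big(\tfrac12G_\Pi(x,y)+\eta+2\cdot\mathbf 1\{(x,y)\text{ is bad}\}\Big).\tag{12}$$
Here and below, the expectation is over $\lambda$ and $\Pi\sim Q_\lambda$, restricted to $\Pi\ne\dagger$. Including the diagonal in (12) is harmless because $G_\Pi(x,x)\ge0$.

We have $\mathbb Ew(x)^2\le1$, and Lemma 15 gives $\mathbb Ew(x)^4\lesssim1$. By Cauchy–Schwarz, the last two terms of (12) contribute at most
$$\mathbb E\Big[\Big(\eta N+2\sqrt{(\nu\times\nu)\{\text{bad pairs}\}}\Big)\int w^2\Big],$$
which is negligible.

It remains to bound the quadratic form $\mathcal G(w)=\iint w(x)w(y)G_\Pi(x,y)$. Set $W=n^{1/16}$, $w_1=\min(w,W)$ and $w_2=w-w_1$. The form is positive semidefinite, so $\mathcal G(w)\le2\mathcal G(w_1)+2\mathcal G(w_2)$. For the second term,
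$$\mathcal G(w_2)\le\Big(\int w_2\Big)^2\le W^{-2}N\int w^4,$$
and this has negligible expectation.

Theorem 12(c) holds for every bounded weight function, so we may apply it to $w_1$ even though $w_1$ depends on the whole transcript. Summing over the at most $T$ epochs gives
$$\mathcal G(w_1)\lesssim\int(w-1)^2+O^*(TW^2B^{-3/2})\le\int(w-1)^2+O^*(n^{-1/8}).$$
Finally, the definition of $w$ and part (ii) give
$$\mathbb E\int(w-1)^2\le2\int\mathbb EH^2(Q_\lambda,Q_{\lambda+x})\lesssim S/L+o(1).$$
This proves (iii). ∎

## A Proofs

**Proof** [of Lemma 2] Let $h=\sum_s\mathbb E(1-\sqrt{a_s})$ and $Y_s=\prod_{i\le s}\sqrt{a_i}$. Stop this process when it first exceeds $2$, or at time $r$, and call the stopped value $Y$.

The conditional mean of $1-\sqrt{a_s}$ is nonnegative, and $Y_{s-1}\le2$ before stopping. Hence $\mathbb EY\ge1-2h$. The process $Y_s^2$ is a supermartingale, so $\mathbb E(Y-1)^2\le2-2\mathbb EY\le4h$. When $Y>2$, we have $Y\le2(Y-1)^2$, and therefore $\mathbb E[Y\mathbf 1\{Y>2\}]\le8h$. It follows that
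$$\mathbb EY_r\ge\mathbb E[Y\mathbf 1\{Y\le2\}]\ge1-10h.\qquad∎$$

**Proof** [of Lemma 3] Let $\sigma=\sum_{i\ge2}|u_i|$. Expanding $\prod_{i\ge2}(1+u_i)$ shows that
$$\Big|R-1-\sum_iu_i\Big|\lesssim\sigma(|u_1|+\sigma).$$
If $|u_1|\le1/2$, then $R\ge1/4$. In this case $D$ is at most four times the square of this difference, which is $O(\beta r\sum_iu_i^2)$. If $|u_1|>1/2$, then $D$ is at most the difference itself, which is $O(\beta\varphi(u_1))$.

Expanding one order further leaves the remainder $O(\sigma^2(|u_1|+\sigma))=O(\beta r\sum_iu_i^2)$. ∎

**Proof** [of Lemma 4] Regard $\psi_\lambda=\sqrt{Q_\lambda}$ as a Euclidean unit vector, and put $\partial_x\psi_\lambda=\psi_{\lambda+x}-\psi_\lambda$. Differentiating the Poisson probabilities gives
$$f'(\theta)=\int\mathbb E\big[Q_{\lambda+x}(E)-Q_\lambda(E)\big].$$
Pointwise, $Q_{\lambda+x}-Q_\lambda=(\psi_{\lambda+x}+\psi_\lambda)\,\partial_x\psi_\lambda$. The Mecke identity turns this into
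$$\theta f'(\theta)=\mathbb E\langle\mathbf 1_E\psi_\lambda,Y_\lambda\rangle,\qquad Y_\lambda=\sum_{x\in\lambda}\partial_x\psi_{\lambda-x}+\theta\int\partial_x\psi_\lambda.$$
Thus $(\theta f'(\theta))^2\le\mathbb E\|Y_\lambda\|^2$.

Expand the square, apply the Mecke identity to each sum, and symmetrize in $x$ and $y$. This gives
$$\mathbb E\|Y_\lambda\|^2=\theta\int\mathbb E\|\partial_x\psi_\lambda\|^2+\theta^2\iint\mathbb E\big\langle\partial_x\psi_\lambda+\partial_x\psi_{\lambda+y},\ \partial_y\psi_\lambda+\partial_y\psi_{\lambda+x}\big\rangle.$$
The first integrand is $2H^2(Q_\lambda,Q_{\lambda+x})$. The two vectors in the second are $(\psi_{\lambda+x+y}-\psi_\lambda)\pm(\psi_{\lambda+x}-\psi_{\lambda+y})$. Their inner product is
$$\|\psi_{\lambda+x+y}-\psi_\lambda\|^2-\|\psi_{\lambda+x}-\psi_{\lambda+y}\|^2=2\mathrm{BC}(Q_{\lambda+x},Q_{\lambda+y})-2\mathrm{BC}(Q_\lambda,Q_{\lambda+x+y}).\qquad∎$$
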